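\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\En}{\operatorname{En}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\op}{{\rm op}}
\allowdisplaybreaks

\begin{document}

\title{Sharp Computational Thresholds for Sparse Signal Recovery\\ under Null Space Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines which null space conditions allow sparse signals to be recovered in polynomial time, when the sparsity is a fixed fraction of the dimension. We treat every condition of the form $\Phi(h)\ge\alpha\|h\|$ for all null vectors $h$, where $\Phi$ is a homogeneous, continuous functional of the distribution of the entries. Each such condition has a sharp threshold $\alpha_c$, given by a variational formula over scalar random variables. If $\alpha>\alpha_c$, a deterministic polynomial-time algorithm recovers all sparse signals exactly and stably. If $\alpha<\alpha_c$, no polynomial-time algorithm does so, unless the randomized Exponential Time Hypothesis fails. As a consequence we obtain the computational threshold for the restricted isometry condition $\delta_{2k}^A\le\delta$ among matrices with $\|A\|_\op^2\le1+\delta$. It lies between $7/9$ and $7/8$, whereas $\ell_1$ minimization fails above $1/\sqrt2$ and the signal is identifiable for every $\delta<1$.
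\end{abstract}

\section{Introduction}

Compressed sensing rests on the discovery that sparse solutions of underdetermined linear systems can often be found efficiently. See Cand\`es and Tao \cite{CT} and Donoho \cite{Donoho}. In the basic model one is given $A\in\R^{n\times p}$ and
\begin{equation}\label{eq:model}
y=A\beta,
\end{equation}
where $\beta\in\R^p$ has at most $k$ nonzero entries. For an arbitrary $A$, finding $\beta$ is NP-hard (Natarajan \cite{Nat}). A central question is therefore which conditions on $A$ make the problem tractable.

For one algorithm, $\ell_1$ minimization, the question is well understood. Its success is equivalent to the null space property; see Gribonval and Nielsen \cite{GN} and Cohen, Dahmen and DeVore \cite{CDD}. In terms of the restricted isometry property (RIP), Cai and Zhang proved that $\delta_k^A<1/3$ is sharp \cite{CZ1} and that $\delta_{tk}^A<\sqrt{1-1/t}$ is sharp for $t\ge4/3$ \cite{CZ2}. At $t=2$ the latter matches an example of Davies and Gribonval \cite{DG}. Zhang and Li \cite{ZL} settled the remaining orders. These bounds are sharp in two different senses. At $\delta_k^A=1/3$ two sparse signals can have the same measurements, so every method fails. For $1/\sqrt2<\delta_{2k}^A<1$ the signal is still determined by the data, and the counterexamples concern only $\ell_1$ minimization.

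Lower bounds against all efficient algorithms have also been obtained. Zhang, Wainwright and Jordan \cite{ZWJ} and Gupte, Vafa and Vaikuntanathan \cite{GVV} treat sparse regression with ill-conditioned designs. Lin, Mirrokni and Woodruff \cite{LMW} determine the optimal exponent of the condition number in sparse least squares, under the Small-Set Expansion Hypothesis. Other work shows that the conditions themselves are hard to verify or to approximate; see Tillmann and Pfetsch \cite{TP}, Barak et al.\ \cite{BBH} and Bhattiprolu \cite{Bh}. These results do not locate the constant at which a condition ceases to guarantee efficient recovery.

The goal of this paper is to locate that constant for a general family of conditions. Let $k=\rho p$ with $\rho$ fixed, and identify a vector with the distribution of a uniformly chosen entry. We consider conditions of the form
\begin{equation}\label{eq:NS}
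\Phi(h)\ \ge\ \alpha\,\|h\|_2/\sqrt p\qquad\text{whenever } Ah=0,
\end{equation}
where $\Phi$ is homogeneous and continuous. They include robust $\ell_1$ and $\ell_q$ null space properties, the width property, and the RIP with a bound on the operator norm. We show that there are exactly two obstructions to efficient recovery under \eqref{eq:NS}. The first is familiar: the condition may admit a $2k$-sparse null vector. The second is that, for some pair of random variables $(X,Y)$ with $\Pr(X\ne0)\le\rho$, the condition may admit \emph{every} linear combination of
\[
X-\E[X\mid Y]\qquad\text{and}\qquad \sqrt{\operatorname{Var}(X\mid Y)}\;G,
\]
where $G$ is an independent standard normal variable. One should think of $X$ as an entry of the signal and of $Y$ as what has been learned about it. The second obstruction says that the remaining error can be concealed among Gaussian null vectors with the same variances. When both obstructions are absent, we give a polynomial-time algorithm. When the second is present, we prove that none exists under the randomized Exponential Time Hypothesis (ETH).

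The resulting threshold is in general neither that of $\ell_1$ minimization nor that of identifiability. For matrices with $\delta_{2k}^A\le\delta$ and $\|A\|_\op^2\le1+\delta$, and for $\rho\le1/8$, the three thresholds are respectively
\[
\delta=1/\sqrt2,\qquad \delta=1,\qquad\text{and}\qquad \delta=\delta_c\in[7/9,\,7/8].
\]

The closest precedent for the form of the result is Raghavendra's theorem \cite{Rag} on constraint satisfaction, in which the failure of one algorithm is converted into hardness for all. Our lower bound rests on a worst-case analogue of non-Gaussian component analysis. The average-case problem is known to be hard for statistical query and low-degree algorithms \cite{DKS,MW} and, for special hidden distributions, under lattice assumptions \cite{BRST}.

The paper is organized as follows. Section \ref{sec:prelim} defines the conditions and their thresholds. Section \ref{sec:main} states the key tool, the Hidden Component Lemma, and then the two main theorems. Section \ref{sec:rip} applies them to the RIP and discusses what remains open. All proofs are in Section \ref{sec:proofs}.

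\section{Notations and Preliminaries}\label{sec:prelim}

Fix a rational $\rho\in(0,1/2)$ and consider dimensions $p$ for which $k=\rho p$ is an integer. For $h\in\R^p$, the vector $h_{\max(s)}$ retains the $s$ entries of largest magnitude, and $h_{-\max(s)}=h-h_{\max(s)}$. The null space of $A$ is $\cN(A)$. The constant $\delta_s^A$ is the least $\delta$ such that $|\,\|Av\|_2^2-\|v\|_2^2\,|\le\delta\|v\|_2^2$ for all $s$-sparse $v$.

For a random variable $V$ put $\|V\|=(\E V^2)^{1/2}$. A vector $h\in\R^p$ is also regarded as the random variable $h_i$ with $i$ uniform, so that $\|h\|=\|h\|_2/\sqrt p$. Convergence in distribution is metrized by
\[
d(V,V')=\sum_{j\ge1}2^{-j}\,|\E f_j(V)-\E f_j(V')|
\]
for a suitable fixed sequence of $1$-Lipschitz functions $f_j:\R\to[-1,1]$. Note that $d(V,V')\le\E|V-V'|$.

A real functional $\Phi$ of the distribution of $V$ is \emph{admissible} if $\Phi(cV)=|c|\Phi(V)$ for all real $c$ and $\Phi$ is $d$-continuous on $\{\|V\|\le1\}$. By compactness, $\Phi$ is then uniformly continuous on $\{\|V\|\le2\}$. For $\alpha>0$ we say that $A$ satisfies ${\rm NS}(\Phi,\alpha)$ if \eqref{eq:NS} holds. Write $V^*$ for the decreasing rearrangement of $|V|$ on $(0,1)$. The following functionals are admissible.
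\begin{itemize}
\item $\Phi_t(V)=(\int_{t\rho}^1V^{*2})^{1/2}$ gives the spread condition $\|h_{-\max(tk)}\|_2\ge\alpha\|h\|_2$ of \cite{GLR}.
\item $\E|V|$ gives the width property of Kashin and Temlyakov \cite{KT}.
\item $(\int_\rho^1V^{*q})^{1/q}-(\int_0^\rho V^{*q})^{1/q}$, for $0<q\le1$, gives a robust $\ell_q$ null space property.
\end{itemize}

A \emph{profile} is a pair $(X,Y)$ of random variables taking finitely many values, with $X$ real. With $G$ standard normal and independent of the pair, put
\[
H=X-\E[X\mid Y],\qquad \sigma^2=\operatorname{Var}(X\mid Y),\qquad H_\phi=H\cos\phi+\sigma G\sin\phi .
\]
Then $\|H_\phi\|=\|H\|$ for every angle $\phi$. Define
\begin{align}
\alpha_0&=\sup\{\Phi(V):\ \Pr(V\ne0)\le2\rho,\ \|V\|\le1\},\nonumber\\
\alpha_G&=\sup\Big\{\min_\phi\Phi(H_\phi):\ (X,Y)\text{ a profile},\ \Pr(X\ne0)\le\rho,\ \|H\|\le1\Big\},\label{eq:alphaG}\\
\alpha_c&=\max(\alpha_0,\alpha_G).\nonumber
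\end{align}
All three numbers are nonnegative. To \emph{thin} a profile by $\tau$ is to replace it, with probability $\tau$, by $(0,*)$, where $*$ is a new label. This multiplies $\Pr(X\neq0)$ and $\|H\|^2$ by $1-\tau$, and moves each $H_\phi$ by at most $2\tau$ in the metric $d$.

Inputs to algorithms are rational. The parameters $\rho,\Phi,\alpha$ are fixed, and the degree of a polynomial running time may depend on them. The \emph{size} $N$ of a 3-CNF formula is its number of variables plus its number of clauses. By the sparsification lemma \cite{IPZ}, the randomized ETH is equivalent to the following statement: for some $c>0$, no bounded-error randomized algorithm decides satisfiability in time $O(2^{cN})$.

\section{Sharp Thresholds for Polynomial-Time Recovery}\label{sec:main}

We first state the tool behind the lower bound, and then the main results.

\subsection{Hidden Component Lemma}

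The lemma encodes a satisfying assignment as one vector of a subspace. That vector has any prescribed distribution, and every vector of the subspace looks like a combination of it with Gaussian noise.

\begin{Lemma}[Hidden Component Lemma]\label{lm:hidden}
Fix $\epsilon,\gamma>0$ and a profile with rational values and probabilities and with $H\not\equiv0$. There is a randomized algorithm which, given a satisfiable 3-CNF formula of sufficiently large size $N$, runs in time $2^{\gamma N}$ and produces labels $Y_1,\dots,Y_p$ and a rational basis of a subspace $\cN\subset\R^p$, with $\rho p$ an integer. With probability at least $2^{-\gamma N}$ the following hold.
\begin{enumerate}
\item[(i)] For some $h^*\in\cN$, the empirical distribution of the pairs $(h_i^*,Y_i)$ is within $\epsilon$ of the distribution of $(H,Y)$ in total variation.
\item[(ii)] Every vector in $\cN$ is a multiple of some $h\in\cN$ with $\|h\|\le\|H\|+\epsilon$ and $\min_\phi d(h,H_\phi)\le\epsilon$.
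\item[(iii)] Given $h^*$, the algorithm finds a satisfying assignment in further time $2^{\gamma N}$.
\end{enumerate}
\end{Lemma}

Inapproximability results such as \cite{BBH,Bh} control all vectors of a subspace when the formula is unsatisfiable. Here the control in (ii) holds when the formula is satisfiable. This is what allows a recovery algorithm to be applied.

\subsection{Sparse signal recovery}

The first theorem is unconditional.

\begin{Theorem}\label{th:alg}
Let $\Phi$ be admissible and $\alpha>\alpha_c$. There is a deterministic polynomial-time algorithm which recovers every $k$-sparse $\beta$ exactly from $(A,A\beta)$, for every $A$ satisfying ${\rm NS}(\Phi,\alpha)$. For an arbitrary $\beta\in\R^p$ and any integer $J\geq1$, it returns, in time polynomial in $J$ and the input length, a vector $\hat\beta$ with
\begin{equation}\label{eq:stable}
\|\hat\beta-\beta\|_2\le C\|\beta_{-\max(k)}\|_2+2^{-J}\|\beta\|_2,
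\end{equation}
where $C$ depends only on $\rho,\Phi,\alpha$.
\end{Theorem}

The second theorem shows that no efficient method can do better.

\begin{Theorem}\label{th:hard}
Let $\Phi$ be admissible and $0<\alpha<\alpha_c$. Under the randomized ETH, no randomized polynomial-time algorithm recovers every $k$-sparse $\beta$ from $(A,A\beta)$, with probability at least $2/3$, for every $A$ satisfying ${\rm NS}(\Phi,\alpha)$. If $\alpha<\alpha_0$, no method does so, regardless of running time.
\end{Theorem}

\begin{Remark}{\rm
Noise is covered by \eqref{eq:stable}. Suppose $A$ has full row rank and $y=A\beta+z$. Then $y=A(\beta+A^+z)$, so the error is at most a constant times $\|\beta_{-\max(k)}\|_2+\|A^+z\|_2$, up to the term that vanishes with $J$.}
\end{Remark}

\begin{Remark}{\rm
The algorithm never evaluates $\Phi$; the condition enters only through its accuracy parameters. It maintains a Gaussian distribution on $\cN(A)$ and adjusts its variances to match those of the unknown error. The adjustment uses matrix multiplicative weights \cite{AK}, with tests in the style of multicalibration \cite{HKRR}. Only $O(\log p)$ corrections are needed and each has boundedly many options, so all sequences of corrections can be tried.}
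\end{Remark}

\section{Consequences for the RIP}\label{sec:rip}

Let $\mathcal R_t(\delta)$ be the class of matrices with $\delta_{tk}^A\le\delta$ and $\|A\|_\op^2\le1+\delta$. The extremal matrices in \cite{CZ1,CZ2} are multiples of orthogonal projections and obey this norm bound. Hence the threshold of $\ell_1$ minimization on $\mathcal R_t(\delta)$ is still $\sqrt{1-1/t}$ for $t\ge2$.

\begin{Theorem}\label{th:rip}
Let $t\ge2$ be an integer and $\rho\le1/(4t)$. Let $\alpha_G$ be given by \eqref{eq:alphaG} with $\Phi=\Phi_t$, and put
\[
\delta_c=\frac{1-\alpha_G^2}{1+\alpha_G^2}.
\]
Exact recovery of all $k$-sparse signals over $\mathcal R_t(\delta)$ is possible in polynomial time if $\delta<\delta_c$. Under the randomized ETH it is impossible in polynomial time if $\delta>\delta_c$. Moreover,
\[
\sqrt{1-\frac1t}\ <\ 1-\frac2{6t-5}\ \le\ \delta_c\ \le\ 1-\frac1{4t},
\qquad\text{and}\qquad \delta_c\ge\frac79\ \text{ when }t=2 .
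\]
\end{Theorem}

For a given order of the RIP and $\delta$ close to $1$, the best efficient algorithm thus tolerates asymptotically between $3/2$ and $2$ times as many nonzero entries as $\ell_1$ minimization. For $t=1$ one finds $\alpha_0^2=1/2$, which corresponds to $\delta=1/3$. The theorem of Cai and Zhang \cite{CZ1} says that at this order $\ell_1$ minimization already reaches the identifiability threshold.

The results have several limitations. The polynomial in Theorem \ref{th:alg} has a very large degree, so the algorithm is not a practical one. The hard matrices have $n/p$ close to $1$, and we do not determine the threshold when $n/p$ is also prescribed. Without the norm bound, the RIP is not presented as a condition of the form \eqref{eq:NS}. Theorem \ref{th:rip} then gives an upper bound on its computational threshold, but not the exact value. The corresponding classification for low-rank matrices is also left open.

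\section{Proofs}\label{sec:proofs}

We prove the three theorems first and then the Hidden Component Lemma. Two cited results and two auxiliary lemmas are collected in Section \ref{sec:tech}.

\subsection{Proof of Theorem \ref{th:alg}}

Write $\cN=\cN(A)$, and call $w$ \emph{feasible} if $Aw=y$. Put $e(w)=\|w_{-\max(k)}\|$. Let $\epsilon\in(0,1)$ be a small constant. In this proof $o(1)$ denotes a quantity that tends to $0$ with $\epsilon$, uniformly in $p$, $A$ and $\beta$.

The main step is to improve a feasible vector $w$. Let $h=\beta-w\in\cN$ be nonzero. Suppose that $e(\beta)\le\epsilon\|h\|$ and that we know a number $R$ with $\|h\|\le R\le2\|h\|$. For the analysis, rescale so that $\|h\|=1$, and let $\theta=h/\sqrt p$.

\medskip\noindent\textbf{Step 1. Three conditions that cannot hold together.}
Let $\Sigma$ be a positive semidefinite matrix of trace $1$ with range in $\cN$, and put $s_i=(p\Sigma_{ii})^{1/2}$. Then $\|s\|=1$. Divide $[-R/\epsilon,R/\epsilon]$ into intervals of length at most $\epsilon R/2$, and $[0,1/\epsilon]$ into intervals of length at most $\epsilon$. In each case regard the rest of the line as one more cell. Group the indices $i$ into \emph{classes} according to the cells containing $w_i$ and $s_i$. There are at most $K=O(\epsilon^{-4})$ classes. Let $Y$ be the class of a uniform index $i$. We claim that for small $\epsilon$ at least one of the following fails:
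\begin{equation}\label{eq:three}
\|\Sigma\|_\op\le\epsilon^2,\qquad
\E\big|\E[h_i^2-s_i^2\mid Y]\big|\le\epsilon^2,\qquad
\big\|\E[h_i\mid Y]\big\|\le\epsilon .
\end{equation}

Suppose all three hold. Let $\beta'=\beta_{\max(k)}$. Define $X=\beta'_i$ if $|w_i|\le R/\epsilon$, and $X=h_i$ otherwise. Since $\|\beta'-w\|\le2$,
\[
\Pr(X\ne0)\le\rho+\Pr(|\beta_i'-w_i|>1/\epsilon)\le\rho+4\epsilon^2 .
\]
The variable $X-h_i$ equals $w_i+(\beta_i'-\beta_i)$ in the first case and $0$ in the second. It is therefore within $2\epsilon$ in norm of a function of $Y$. With the third condition, this shows that the profile $(X,Y)$ has $\|H-h_i\|\le3\epsilon$. After thinning by $4\epsilon^2/\rho$, the definition \eqref{eq:alphaG} provides an angle $\phi$ with
\begin{equation}\label{eq:angle}
\Phi(H_\phi)\le\alpha_G+o(1).
\end{equation}

We next compare $\sigma$ with $s_i$. Put $\sigma_1^2=\E[h_i^2\mid Y]$ and $\sigma_2^2=\E[s_i^2\mid Y]$. The triangle inequality within each class gives $\|\sigma-\sigma_1\|\le3\epsilon$. The second condition gives $\|\sigma_1-\sigma_2\|\le\epsilon$. Also $|\sigma_2-s_i|\le\epsilon$ outside the event $s_i>1/\epsilon$, which has probability at most $\epsilon^2$, and $\|\sigma_2-s_i\|\le2$. Hence $\E|\sigma-s_i|\le7\epsilon$, and
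\[
d(h_i\cos\phi+s_iG\sin\phi,\ H_\phi)\le10\epsilon .
\]

Let $\mathbf g$ be a standard Gaussian vector and consider the null vector
\[
v=h\cos\phi+\sqrt p\,\Sigma^{1/2}\mathbf g\,\sin\phi .
\]
The mean of $p^{-1}\sum_if_j(v_i)$ is $\E f_j(h_i\cos\phi+s_iG\sin\phi)$, and $\E\|v\|^2=1$. By the first condition, $p^{-1}\sum_if_j(v_i)$ and $\|v\|$ are $\epsilon$-Lipschitz functions of $\mathbf g$. By the Gaussian Poincar\'e inequality their variances are at most $\epsilon^2$. So some realization has $d(v,H_\phi)=O(\epsilon)$ and $\|v\|=1+O(\epsilon)$. Then \eqref{eq:NS} and \eqref{eq:angle} give $\alpha\le\alpha_G+o(1)$, which is false for small $\epsilon$. Fix such an $\epsilon$.

\medskip\noindent\textbf{Step 2. Finding a direction correlated with the error.}
Let $\Pi$ be the orthogonal projection onto $\cN$ and let $\tau=\epsilon^2/4$. Build a tree whose nodes are symmetric operators $S$ on $\cN$, with root $S=0$. At a node, form $\Sigma=e^S/\tr e^S$, extended by zero on $\cN^\perp$. Compute its classes and a top unit eigenvector $u$. The children of the node are the operators $S+\tau\Pi T\Pi$, where $T$ is either $-uu^T$ or a diagonal sign matrix constant on classes. At each node, record $\pm u$ and the vectors $\pm\Pi1_B/\|\Pi1_B\|_2$ for all classes $B$ with $\Pi1_B\ne0$.

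Put $c=\epsilon/\sqrt K$, where we may assume $K\ge2$. Suppose that no vector recorded at a node has inner product at least $c$ with $\theta$. Then
\[
\|\E[h_i\mid Y]\|^2=\sum_B\langle\theta,1_B\rangle^2/|B|\le\epsilon^2,
\]
so one of the first two conditions in \eqref{eq:three} fails. In either case some permitted $T$ satisfies
\[
\theta^TT\theta-\tr(T\Sigma)\ge\epsilon^2/2=2\tau .
\]
Indeed, take $T=-uu^T$ if the first condition fails, and the signs of $\E[h_i^2-s_i^2\mid Y]$ if the second fails. The Golden--Thompson inequality gives
\[
\log\tr e^{S+\tau\Pi T\Pi}\le\log\tr e^S+\tau\tr(T\Sigma)+\tau^2 .
\]
Passing to this child therefore lowers $\log\tr e^S-\theta^TS\theta$ by at least $\tau^2$. This quantity is always nonnegative and is at most $\log p$ at the root. Hence some node of depth at most $\tau^{-2}\log p$ records a vector $u'$ with $\langle u',\theta\rangle\ge c$.

Each node has at most $2^K+1$ children, so the tree up to this depth has polynomial size. List the feasible vectors $w'=w+(cR/2)\sqrt p\,u'$ over all recorded $u'$. Since $c/2\le cR/2\le c$, one of them satisfies
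\begin{equation}\label{eq:progress}
\|\beta-w'\|^2\le(1-c^2/2)\|\beta-w\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 3. Iteration.}
Since $\alpha>\alpha_0$ and $\Phi$ is uniformly continuous, there is $C_0\ge1$ such that $\|v\|\le C_0\|v_{-\max(2k)}\|$ for all $v\in\cN$. Every feasible $w$ therefore satisfies
\begin{equation}\label{eq:ident}
\|\beta-w\|\le C_0\,(e(\beta)+e(w)).
\end{equation}
A \emph{phase} starts from a feasible $w$ with $e(w)=a>0$. It applies Step 2 recursively to a constant depth, each time trying all powers of two $R$ in $[a/4,\,4C_0a]$. Among all vectors produced, including $w$, it returns one with the smallest value of $e$.

Suppose $e(\beta)\le\epsilon a/4$. Then $\|\beta-w\|\le2C_0a$ by \eqref{eq:ident}, and Step 2 applies as long as the distance to $\beta$ exceeds $a/4$. By \eqref{eq:progress}, a constant depth suffices to produce $w'$ with $\|\beta-w'\|\le a/4$. Then $e(w')\le a/2$.

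Start from $A^+y$, whose norm is at most $\|\beta\|$. After $j$ phases we have $e(w)\le\max\{4e(\beta)/\epsilon,\ 2^{-j}\|\beta\|\}$. Now \eqref{eq:ident} gives \eqref{eq:stable} with $j=J+O(1)$. The argument tolerates small constant errors, so it suffices to compute exponentials and eigenvectors to inverse polynomial accuracy, keeping the steps exactly in $\cN$.

If $\beta$ is $k$-sparse, it is the unique solution of a rational system on its support and has polynomial bit length. For a polynomially large $J$, the $k$ largest entries of $\hat\beta$ therefore include this support. The corresponding columns of $A$ are independent, and solving \eqref{eq:model} on them gives $\beta$ exactly. \quad$\square$

\subsection{Proof of Theorem \ref{th:hard}}

Suppose $\alpha<\alpha_0$. By truncating and discretizing a nearly optimal $V$ we obtain, for large $p$, a rational $2k$-sparse $h\ne0$ with $\Phi(h)\ge\alpha\|h\|$. A matrix whose null space is spanned by $h$ satisfies ${\rm NS}(\Phi,\alpha)$ and maps two distinct $k$-sparse vectors to the same point.

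Suppose now $\alpha<\alpha_G$, and choose a profile in \eqref{eq:alphaG} with $\min_\phi\Phi(H_\phi)>\alpha$. After a slight thinning, $\Pr(X\ne0)<\rho$ and $\|H\|<1$. After a slight perturbation, the probabilities and the nonzero values are rational. Apply Lemma \ref{lm:hidden} with $\epsilon$ small, and suppose that it succeeds.

Let $A$ be a rational matrix with null space $\cN$. The vectors $h$ in (ii) have $\|h\|\le1$ and $\Phi(h)\ge\alpha$, so $A$ satisfies ${\rm NS}(\Phi,\alpha)$. Put $\mu_i=\E[X\mid Y=Y_i]$ and $\beta=\mu+h^*$. By (i), the fraction of nonzero entries of $\beta$ is at most $\Pr(X\ne0)+\epsilon\le\rho$. The data $y=A\beta=A\mu$ can be computed without knowing $h^*$.

A recovery algorithm would return $\beta$, hence $h^*$, and hence a satisfying assignment. Stop each run at its time bound, check its output, and repeat the experiment $O(2^{\gamma N})$ times. This decides satisfiability in time $2^{C\gamma N}$, with $C$ independent of $\gamma$. As $\gamma$ is arbitrary, the randomized ETH fails. \quad$\square$

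\subsection{Proof of Theorem \ref{th:rip}}

Let $A\in\mathcal R_t(\delta)$ with $\delta<1$, let $h\in\cN(A)$ have $\|h\|_2=1$, and put $v=h_{\max(tk)}$. Then
\[
(1-\delta)\|v\|_2^2\le\|A(v-\langle v,h\rangle h)\|_2^2\le(1+\delta)\|v\|_2^2\,(1-\|v\|_2^2).
\]
So $A$ satisfies ${\rm NS}(\Phi_t,\alpha)$ with $\alpha^2=(1-\delta)/(1+\delta)$. Conversely, under this condition the projection of a $tk$-sparse unit vector onto $\cN(A)$ has squared length at most $1-\alpha^2$. Hence $\sqrt{1+\delta}$ times the projection onto $\cN(A)^\perp$ belongs to $\mathcal R_t(\delta)$. It is a rational matrix for a dense set of $\delta$. Since $\alpha_0=0$ for $t\ge2$, Theorems \ref{th:alg} and \ref{th:hard} show that $\delta_c$ is the threshold. It remains to prove that
\begin{equation}\label{eq:bounds}
\frac1{8t-1}\le\alpha_G^2\le\frac1{6(t-1)},\qquad\text{and}\qquad\alpha_G^2\le\frac18\ \text{ when }t=2 .
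\end{equation}
The strict inequality in the theorem follows from $6(t-1)>(\sqrt t+\sqrt{t-1})^2$. Note that $\Phi_t(V)^2$ is the smallest second moment that remains after discarding an event of probability $t\rho$.

\medskip\noindent\textbf{Upper bounds.}
Take any profile in \eqref{eq:alphaG} and let $V=H+\lambda\sigma G$ with $\lambda=1/(4\sqrt{t-1})$. Condition on a value of $Y$ with $\sigma>0$. Let $m$ be the conditional mean of $X$, and let $\pi$ be the conditional probability that $X\ne0$. The Cauchy--Schwarz inequality gives $m^2\le\pi(m^2+\sigma^2)$. With $u=(t-1)m^2/\sigma^2$, this says that
\[
(1-\pi)u\le(t-1)\pi,\qquad\text{equivalently}\qquad 1-\pi\le\frac{t-1}{t-1+u}.
\]
On $\{X=0\}$, the variable $|V|$ is distributed as $\sigma|\sqrt u+G/4|/\sqrt{t-1}$. Discard $\{X\ne0\}$. Within $\{X=0\}$, discard everything if $u\geq1$, and otherwise discard $\{G>x\}$, where $\Pr(G>x)=u$. The discarded conditional probability is at most $t\pi$, so the total is at most $t\rho$. For $u<1$, the remaining conditional second moment is at most $\sigma^2\psi(u)/(t-1+u)$, where
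\[
\psi(u)=\E[(\sqrt u+G/4)^2;\,G\le x]=u(1-u)-\frac{\sqrt u}{2}\cdot\frac{e^{-x^2/2}}{\sqrt{2\pi}}+\frac1{16}\E[G^2;\,G\le x].
\]
Comparing the Gaussian measures of a square and its inscribed disc gives $4u(1-u)\le e^{-x^2/2}$. For $u\le1/2$ we have $\E[G^2;G\le x]\le1-u$. Using also $u^{3/2}\ge3u/4-1/16$, we get
\[
\psi(u)\le(1-u)\big(u-0.79u^{3/2}+1/16\big)\le(1-u)(0.112+0.41u).
\]
For $u>1/2$ we have $\psi(u)\le(1-0.79/\sqrt2)/4+1/32<0.15$. In both cases $\psi(u)\le1/6$ and $\psi(u)\le\frac{17}{128}(1+u)$. Since $V/\sqrt{1+\lambda^2}$ is one of the variables $H_\phi$, and $1+\lambda^2=17/16$ when $t=2$, the upper bounds in \eqref{eq:bounds} follow.

\medskip\noindent\textbf{Lower bound.}
Let $Y=1$ with probability $4t\rho$, and let $X=0$ otherwise. Given $Y=1$, let $X$ be a multiple of a Bernoulli variable with mean $1/(4t)$, scaled to have variance $1$. By homogeneity it suffices to condition on $Y=1$ and to discard probability $1/4$. Then $|H_\phi|$ stochastically dominates $|a+bG|$, where $a^2=\cos^2\phi/(4t-1)$ and $b^2=\sin^2\phi$. If $\Pr(G\in B)\ge3/4$, the symmetric set $B'=B\cap(-B)$ has Gaussian measure at least $1/2$. Consequently
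\[
\E[(a+bG)^2;\,G\in B]\ge\frac{a^2}2+b^2\,\E[G^2;\,G\in B']\ge\frac{\cos^2\phi}{8t-2}+0.07\sin^2\phi\ge\frac1{8t-1}.
\]
Here we used that the central half of the normal distribution carries second moment $0.0713\ldots$ \quad$\square$

\subsection{Proof of Lemma \ref{lm:hidden}}

We use the following lemma, which is proved in the next subsection.

\begin{Lemma}\label{lm:spread}
Fix $\eta\in(0,1/2)$, $\gamma>0$ and a finite field $\F$ of characteristic two and order $P\ge64/\eta^2$. There is a randomized algorithm which, given a satisfiable 3-CNF formula of sufficiently large size $N$, runs in time $2^{\gamma N}$ and produces a vector space $\Omega$ over $\F$, an integer $j$, and a rational basis of a subspace $U\subset\R^\Omega$. With probability at least $2^{-\gamma N}$ there is a $j$-dimensional subspace $S\subset\Omega$ such that
\begin{enumerate}
\item[(a)] $1_S\in U$, and a satisfying assignment can be computed from $S$ in time $2^{\gamma N}$;
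\item[(b)] $\|u1_T\|_2^2\le\eta\|u\|_2^2$ whenever $u\in U$, $u\perp1_S$ and $|T|\le|S|/\eta$.
\end{enumerate}
\end{Lemma}

We pass from $U$ to $\cN$ through weighted sums of independent variables. Such a sum has the prescribed distribution when there is one weight, and is nearly Gaussian when all weights are small. This device appears in geometric inapproximability results \cite{GRSW,BRS}.

Let $I\subset\Omega$ be the zero set of a uniformly random affine map $\Omega\to\F^j$. The events $\{x\in I\}$ are pairwise independent and have probability $1/|S|$. The map is bijective on $S$, and so $|I\cap S|=1$, with probability at least $1-1/(P-1)$. Independently draw $Y$. Given $Y$, draw independent copies $H^{(x)}$, $x\in\Omega$, from the conditional distribution of $H$. Define
\[
\ell(u)=\sum_{x\in I}H^{(x)}u(x),\qquad\text{so that}\qquad\E\,\ell(u)^2=\|H\|^2\|u\|_2^2/|S| .
\]
The pair $(\ell(1_S),Y)$ is within $1/(P-1)$ of $(H,Y)$ in total variation.

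Let $u\in U$ with $\|u\|_2^2=|S|$. Write $u=1_S\cos\phi+u'$ with $u'\perp1_S$ and $\phi\in[0,\pi]$. The set $T=S\cup\{x:u'(x)^2>2\eta\}$ has at most $|S|/\eta$ points. By (b), $\E\,\ell(u'1_T)^2\le\eta\|H\|^2$. Put $u''=u'-u'1_T$ and $\nu=\sum_{x\in I}u''(x)^2$. Then $|\E\nu-\sin^2\phi|\le\eta$, and pairwise independence gives $\operatorname{Var}\nu\le2\eta$.

Given $(Y,I)$, the variable $\ell(u'')$ is independent of $\ell(1_S)$. It is a sum of independent centered terms of magnitude $O(\sqrt\eta)$, with total variance $\sigma^2\nu$. By the central limit theorem in Wasserstein distance, it is within $O(\sqrt\eta)$ of $\sigma\sqrt\nu\,G$. Altogether,
\begin{equation}\label{eq:pop}
d(\ell(u),H_\phi)=O(\eta^{1/4}),
\end{equation}
with a constant that depends only on the profile.

Take independent copies $(\ell_i,Y_i)$, $i\le p$, where $p$ is the least integer above $N|\Omega|^4$ with $\rho p$ integral. Let $\cN=\{(\ell_i(u))_{i\le p}:u\in U\}$. With suprema over $\|u\|_2^2=|S|$, every $1$-Lipschitz $f$ satisfies
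\begin{align*}
\E\sup_u\Big|\frac1p\sum_if(\ell_i(u))-\E f(\ell(u))\Big|&\le4\|H\|\sqrt{|\Omega|/p},\\
\E\sup_u\Big|\frac1p\sum_i\ell_i(u)^2-\|H\|^2\Big|&\le\max H^2\cdot|\Omega|^2/\sqrt p .
\end{align*}
The first bound follows from symmetrization and contraction. The second follows by estimating the error of the sample covariance in Frobenius norm. Both tend to $0$ as $N\to\infty$.

For small $\eta$, these bounds and \eqref{eq:pop} give (ii) with probability tending to one. The law of large numbers gives (i) with $h^*=(\ell_i(1_S))_i$. The second bound also shows that $u\mapsto(\ell_i(u))_i$ is injective. So $h^*$ determines $1_S$ by linear algebra, and (a) gives (iii). All costs are polynomial in $N$ and $|\Omega|$, and it remains to apply Lemma \ref{lm:spread} with a smaller $\gamma$. \quad$\square$

\subsection{Proof of Lemma \ref{lm:spread}}

The space $U$ will consist of functions whose Fourier transforms are supported on a set $E$. The assignment is encoded by a subspace $L\subset E$. Indicators of subspaces are extremal for the uncertainty principle \cite{DS}, and we show that $E\setminus L$ supports nothing comparable.

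Let $\chi(x)=(-1)^{\operatorname{Tr}x}$ on $\F$. On any $\F^D$, let $\hat f(y)=P^{-D/2}\sum_xf(x)\chi(\langle x,y\rangle)$; this transform is an orthogonal involution. A \emph{flat} is an affine subspace over $\F_2$.

\medskip\noindent\textbf{The construction.}
Write each clause as two quadratic equations, using one auxiliary variable, and add $x^2=x$ for each original variable. Add the random parity equations of Valiant and Vazirani \cite{VV}. With probability $\Omega(1/N)$ the system then has exactly one solution over $\F$. Make it homogeneous with a variable $x_0$ and the equation $x_0^2=1$, which forces $x_0=1$. There are at most $3N$ unknowns and $3N$ equations. Apply Lemma \ref{lm:query} with a large constant $d$, and adopt its notation $g,q,\cW,\cQ(w),\cA_M,L_M,M^*$.

Choose a linear map $\Enc:\F^q\to\F^{2q}$ that sends each nonzero vector to one with at least $\sqrt q$ nonzero entries. A random map has this property with probability $1-o(1)$. Let $\Xi=(\F^g\times\F^g)^{2q}$. Its points are $\xi=(\xi_i)_{i\le2q}$, with \emph{blocks} $\xi_i=(u_i,v_i)$. For $w\in\cW$ define
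\[
E_i(w)=\{(u,v):\ \langle c,v\rangle=\Enc(r)_i\ \text{ for all }c,r\text{ with }(c,u,r)\in\cQ(w)\},\qquad E(w)=\prod_iE_i(w).
\]
The queries $(u,u,0)$ and $(c,0,0)$ ensure that on $E_i(w)$,
\begin{equation}\label{eq:block}
\langle u,v\rangle=0,\qquad\text{and}\qquad u=0\ \text{ implies }\ v=0 .
\end{equation}
Put $\kappa=P^{2g}$ and $\Lambda=P^{2gq}=|\Xi|^{1/2}$. Form $W\subset\cW$ by keeping each point independently, with probability the largest power of two not exceeding $|\cW|^{-1/\kappa}$. Set
\begin{gather*}
\Omega=\cW\times\Xi,\qquad E=\{(w,\xi):\ w\in W,\ \xi\in E(w)\},\\
U=\{\varphi\in\R^\Omega:\ \operatorname{supp}\hat\varphi\subset E,\ \ \varphi(\lambda x)=\varphi(x)\text{ for all }x\in\Omega,\ \lambda\in\F\setminus\{0\}\}.
\end{gather*}

Since $|L_{M^*}|=\kappa$, we have $L_{M^*}\subset W$ with probability at least $2^{-\kappa}/|\cW|$. Condition on this event. Then $W$ is the union of an unconditioned random set and $\kappa$ further points. Apply Lemma \ref{lm:bourgain} with $1-2/r=1/\kappa$, followed by H\"older's inequality. With probability at least $1/2$ we obtain, for a constant $\epsilon_1>0$ independent of $N$,
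\begin{equation}\label{eq:light}
\|\hat\varphi\,1_B\|_2^2\le\|\varphi\|_2^2/P\qquad\text{if }\operatorname{supp}\varphi\subset W,\ B\subset\cW,\ |B|\le\epsilon_1|\cW| .
\end{equation}
We have $|\Omega|=P^{2g+6gq}\le P^{54N/d+8g}$. So for large $d$ the running time and the success probability are as claimed. From now on assume that all the random choices have succeeded.

Define alternating matrices $K_i^*$ by $\langle c,K_i^*u\rangle=\Enc(M^*(c,u))_i$, and let
\[
L=\{(w,\xi):\ w\in L_{M^*},\ v_i=K_i^*u_i\text{ for all }i\},\qquad S=L^\perp .
\]
Since $\cA_{M^*}=L_{M^*}\subset W$, the subspace $L$ lies in $E$. Thus $1_S\in U$. The size $|S|=|\cW|\Lambda/\kappa$ is known in advance. From $S$ we compute $L$, then $M^*$, then the assignment. This proves (a).

For (b), fix $T$ with $|T|\le|S|/\eta$. We shall prove that
\begin{equation}\label{eq:goal}
\|\hat f\,1_T\|_2\le\frac6{\sqrt{P\eta}}\qquad\text{if }\operatorname{supp}f\subset E\setminus L,\ \|f\|_2=1 .
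\end{equation}
This suffices. Indeed, split $\varphi\in U$, $\varphi\perp1_S$, into $\varphi_1+\varphi_2$, with transforms supported on $L$ and on $E\setminus L$. The function $\varphi_1$ is constant on cosets of $S$, invariant under scaling, and orthogonal to $1_S$. It therefore vanishes on $S$ and takes each nonzero value at least $(P-1)|S|$ times. Hence $\|\varphi_11_T\|_2^2\le\|\varphi_1\|_2^2/((P-1)\eta)$. With \eqref{eq:goal} this gives $\|\varphi1_T\|_2\le8\|\varphi\|_2/\sqrt{P\eta}\le\sqrt\eta\,\|\varphi\|_2$.

For a function $\psi$, let $\tilde\psi(y)$ be the average of $\psi(x)\chi(\langle x,y\rangle)$ over $x$, and let $\Psi_T(\psi)$ be the matrix $(\tilde\psi(y+y'))_{y,y'\in T}$. This is a compression of multiplication by $\psi$, written in the Fourier basis. Hence, for $\varphi$ supported on a set $D$,
\begin{equation}\label{eq:compress}
\|\hat\varphi\,1_T\|_2^2\le\|\Psi_T(1_D)\|_\op\|\varphi\|_2^2,\qquad
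\|\Psi_T(\psi)\|_\op\le\min\big(\|\psi\|_\infty,\ |T|\,\|\tilde\psi\|_\infty\big).
\end{equation}
Below, $C_1,C_2,\dots$ may depend on $\eta,P,g$ but not on $N$ or $T$. Write $f_w=f(w,\cdot)$.

\medskip\noindent\textbf{Step 1. Light fibers.}
Let $Z$ be the set of $\zeta\in\Xi$ for which $T$ has more than $\epsilon_1|\cW|$ points in $\cW\times\{\zeta\}$. Then $|Z|\le C_1\Lambda$. Applying \eqref{eq:light} in each remaining fiber shows that the squared norm of $\hat f$ on $T\setminus(\cW\times Z)$ is at most $1/P$.

\medskip\noindent\textbf{Step 2. The unstructured part of $Z$.}
As long as what remains of $Z$ has additive energy above $P^{-4}\Lambda^3$, Lemma \ref{lm:freiman} finds a flat of size $O(\Lambda)$ that contains at least a constant times $\Lambda$ of its points. Remove those points. This gives
\[
Z\subset Z_0\cup Z_1\cup\dots\cup Z_J,\qquad\En(Z_0)\le P^{-4}\Lambda^3,
\]
where $J\le C_2$ and $Z_1,\dots,Z_J$ are flats of size at most $C_2\Lambda$.

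By \eqref{eq:block}, each $f_w$ is supported on the quadric $Q(\xi)=\sum_i\langle u_i,v_i\rangle=0$. The indicator of this quadric is the average of $\psi_\lambda=\chi(\lambda Q)$ over $\lambda\in\F$. For $\lambda\ne0$ we have $\tilde\psi_\lambda(\zeta)=\Lambda^{-1}\chi(\lambda^{-1}Q(\zeta))$. Up to signs of rows and columns, $\Psi=\Psi_{Z_0}(\psi_\lambda)$ thus has entries $\Lambda^{-1}\chi(\langle\zeta,B\zeta'\rangle)$ for an invertible linear map $B$. Put $a(y)=\sum_{\zeta'\in Z_0}\chi(\langle y,B\zeta'\rangle)$, so that $\sum_ya(y)^4=\Lambda^2\En(Z_0)$. The Cauchy--Schwarz inequality gives
\[
\|\Psi\|_\op^4\le\|\Psi\Psi^T\|_F^2=\Lambda^{-4}\sum_{\zeta,\zeta''\in Z_0}a(\zeta+\zeta'')^2\le\Lambda^{-3}\En(Z_0)\le P^{-4}.
\]
The term $\lambda=0$ has norm at most $1$ and weight $1/P$. By \eqref{eq:compress} and Parseval's identity in $w$, the squared norm of $\hat f$ on $\cW\times Z_0$ is at most $2/P$.

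\medskip\noindent\textbf{Step 3. Decoding the flats.}
For $1\le j\le J$, let $V_j\subset\Xi$ be the annihilator, under $\chi$, of the direction of $Z_j$. Then $|V_j|\ge\Lambda/C_2$. Restricting a transform to $Z_j$ amounts to multiplying the function by a character and averaging over cosets of $V_j$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:coset}
\|\hat\varphi\,1_{Z_j}\|_2^2\le\tau\|\varphi\|_2^2\qquad\text{if }\operatorname{supp}\varphi\text{ has density at most }\tau\text{ in each coset of }V_j .
\end{equation}

Put $\epsilon_2=1/(PC_2)$. Fix $w$ and a coset $F$ of $V_j$, and partition $F$ in rounds. A cell contained in $E(w)$ is finished. Any other cell takes a value outside $E_i(w)$ in some block $i$. Split it according to the value of $\xi_i$, and discard the parts with values outside $E_i(w)$. The parts are at most $\kappa$ flats of equal size, so each round discards at least a fraction $1/\kappa$ of the unfinished points. After boundedly many rounds, all but $\epsilon_2|F|$ points of $F\cap E(w)$ lie in finished cells. These are flats in $E(w)$ whose directions have index at most $C_3$ in $V_j$. Call them \emph{$j$-pieces over $w$}.

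Take two $j$-pieces, possibly over different $w$, and let $V'$ be the intersection of their directions. Then $|V'|\ge\Lambda/(C_2C_3^2)$. By Lemma \ref{lm:graph}, the projection of either piece to a block has at most $P^g$ points, and the same holds for $V'$. These sizes are powers of two, and $|V'|$ is at most their product over the $2q$ blocks. So in all but $C_4$ blocks the projection of $V'$ has exactly $P^g$ points. In such a block, Lemma \ref{lm:graph} shows that both pieces project onto graphs of alternating matrices. The two graphs coincide, since each equals the projection of $V'$.

Comparing all $j$-pieces with a fixed one, we obtain alternating matrices $K_1^j,\dots,K_{2q}^j$ such that every $j$-piece projects onto the graph of $K_i^j$ in all but $C_4$ blocks. If there are no $j$-pieces, take these matrices to be zero. In particular every $j$-piece lies in
\[
\Gamma_j=\{\xi:\ v_i=K_i^ju_i\text{ for all but at most }C_4\text{ indices }i\}.
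\]
Join $j$ and $j'$ if $K^j_i\ne K_i^{j'}$ for at most $q^{1/3}$ indices $i$, and call the connected components \emph{clusters}. Distinct graphs share at most half of their points. So for $j$ and $j'$ in different clusters,
\begin{equation}\label{eq:overlap}
|\Gamma_j\cap\Gamma_{j'}|\le(4q\kappa)^{2C_4}\,2^{-q^{1/3}}\Lambda=o(\Lambda)\qquad(N\to\infty).
\end{equation}

Fix a cluster $\mathcal C$ and $j_0\in\mathcal C$. Suppose there is a $j$-piece over $w$ with $j\in\mathcal C$, and let $(c,u,r)\in\cQ(w)$. By the definition of $E_i(w)$, the word $(\langle c,K_i^{j_0}u\rangle)_i$ differs from $\Enc(r)$ in at most $C_4+Jq^{1/3}$ places. For large $N$, each of the $\kappa$ pairs $(c,u)$ admits at most one such $r$. So the union of all these places has fewer than $\sqrt q$ elements, and $\Enc$ has a linear left inverse ${\rm Dec}$ that ignores them. The map
\[
M_{\mathcal C}(c,u)={\rm Dec}\big((\langle c,K_i^{j_0}u\rangle)_i\big)
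\]
is alternating and bilinear, and it answers all these queries. Thus $w\in\cA_{M_{\mathcal C}}$ for every such $w$.

Let $f_{\mathcal C}$ be the restriction of $f$ to the points $(w,\xi)$ such that $w\in\cA_{M_{\mathcal C}}$, and $\xi\in\Gamma_j$ for some $j\in\mathcal C$ but for no $j\notin\mathcal C$. Different clusters give disjoint supports. For $j\in\mathcal C$, the support of $(f-f_{\mathcal C})_w$ meets the $j$-pieces over $w$ only inside the sets in \eqref{eq:overlap}. It therefore has density at most $2\epsilon_2$ in every coset of $V_j$. By \eqref{eq:coset},
\begin{equation}\label{eq:approx}
\|(\hat f-\hat f_{\mathcal C})1_{\cW\times Z_j}\|_2^2\le2\epsilon_2\qquad(j\in\mathcal C).
\end{equation}

\medskip\noindent\textbf{Step 4. A single decoded map.}
Let $M=M_{\mathcal C}$. Use the linear coordinates $(w,u,\Delta)$ on $\Omega$, where $\Delta_i=v_i-K_i^*u_i$. Since $K_i^*$ is alternating, $Q(\xi)=\langle u,\Delta\rangle$. We claim that $f_{\mathcal C}$ is supported on a set
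\[
D=\{(w,u,\Delta):\ w\in\cA(\Delta),\ \langle u,\Delta\rangle=0\},\qquad\text{with }|\cA(\Delta)|\le2\kappa/P\text{ for all }\Delta .
\]
If $M\ne M^*$, take $\cA(\Delta)=\cA_M$ and use Lemma \ref{lm:query}. If $M=M^*$, a point of the support has $w=(a,a',b,b')\in L_{M^*}$ but lies outside $L$, so $\Delta\ne0$. The queries $(a,u_i,b(u_i))$ give $\langle a,\Delta_i\rangle=0$ for all $i$. For a given $\Delta\ne0$, at most $\kappa/P$ points $w\in L_{M^*}$ satisfy this. The claim follows.

Now $1_D$ is the average over $\lambda\in\F$ of $\psi_\lambda=1_{\{w\in\cA(\Delta)\}}\chi(\lambda\langle u,\Delta\rangle)$. For $\lambda\ne0$, averaging over $u$ in any Fourier coefficient leaves a single value of $\Delta$. Hence
\[
\|\tilde\psi_\lambda\|_\infty\le\frac{2\kappa}{P|\cW|\Lambda}=\frac2{P|S|}.
\]
By \eqref{eq:compress},
\begin{equation}\label{eq:single}
\|\hat f_{\mathcal C}1_T\|_2^2\le\Big(\frac1P+\frac2{P\eta}\Big)\|f_{\mathcal C}\|_2^2\le\frac3{P\eta}\|f_{\mathcal C}\|_2^2 .
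\end{equation}

Finally, partition the part of $T$ lying over $Z_1\cup\dots\cup Z_J$ into sets $T_j\subset\cW\times Z_j$. On $T_j$, replace $\hat f$ by $\hat f_{\mathcal C}$, where $j\in\mathcal C$. By \eqref{eq:approx}, the total squared error is at most $2J\epsilon_2\le2/P$. By \eqref{eq:single} and $\sum_{\mathcal C}\|f_{\mathcal C}\|_2^2\le1$, the new function has squared norm at most $3/(P\eta)$. Together with Steps 1 and 2,
\[
\|\hat f1_T\|_2\le\frac{1+\sqrt2+\sqrt2}{\sqrt P}+\sqrt{\frac3{P\eta}}\le\frac6{\sqrt{P\eta}},
\]
which is \eqref{eq:goal}. \quad$\square$

\subsection{Technical Lemmas}\label{sec:tech}

The first two lemmas are known. The first is Bourgain's theorem on $\Lambda(r)$ sets \cite{Bou}; see also Talagrand \cite{Tal}.

\begin{Lemma}\label{lm:bourgain}
For each $r>2$ there is $C_r$ with the following property. Let $\varphi_1,\dots,\varphi_m$ be orthonormal functions on a probability space, bounded by $1$ in absolute value. Let $W$ contain each index independently with a common probability of at most $m^{2/r-1}$. With probability at least $1/2$, the inequality $\|\sum_{i\in W}c_i\varphi_i\|_{L^r}\le C_r\|c\|_2$ holds for all $c$.
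\end{Lemma}

The second combines the Balog--Szemer\'edi--Gowers theorem with the Freiman--Ruzsa theorem; see \cite[Chapters 2 and 5]{TV}. The additive energy $\En(Z)$ of a set $Z\subset\F_2^m$ is the number of quadruples in $Z^4$ with sum zero. It is at most $|Z|^3$.

\begin{Lemma}\label{lm:freiman}
For each $K\ge1$ there is $K'$, independent of $m$, with the following property. If $Z\subset\F_2^m$ is nonempty and $\En(Z)\ge|Z|^3/K$, then some flat $F$ has $|F|\le K'|Z|$ and $|F\cap Z|\ge|Z|/K'$.
\end{Lemma}

\begin{Lemma}\label{lm:graph}
Let $F\subset\F^g\times\F^g$ be a flat on which \eqref{eq:block} holds. Then $|F|\le P^g$. If equality holds, then $F=\{(u,Ku):u\in\F^g\}$ for an alternating matrix $K$ over $\F$.
\end{Lemma}

\noindent\textbf{Proof of Lemma \ref{lm:graph}.}
Let $F_1$ be the projection of $F$ to the first factor. The fibers are cosets of one group $F_0$, which is orthogonal to $F_1$ by \eqref{eq:block}. Hence
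\[
|F|=|F_1||F_0|\le|F_1|\,P^g/|\operatorname{span}_\F F_1|\le P^g .
\]
In the case of equality, $F_1$ is a subspace. The fiber over $0$ is then $\{0\}$, so $F_0=\{0\}$ and $F$ is the graph of an additive map $K$ on $\F^g$. Polarizing $\langle u,Ku\rangle=0$ gives $\langle u,Ku'\rangle=\langle u',Ku\rangle$. The right side is $\F$-linear in $u'$, so $K$ is $\F$-linear. \quad$\square$

\medskip
The last lemma adapts the parallel Walsh--Hadamard test of Guruswami, Lin, Ren, Sun and Wu \cite{GLRSW}. Let $\cW$ be the space of tuples $w=(a,a',b,b')$, where $a,a'\in\F^g$ and $b,b':\F^g\to\F^q$ are linear. A \emph{query} is a triple $(c,u,r)\in\F^g\times\F^g\times\F^q$. An alternating bilinear map $M:\F^g\times\F^g\to\F^q$ \emph{answers} the query if $M(c,u)=r$. Put
\[
L_M=\{(a,a',M(a,\cdot),M(a',\cdot)):\ a,a'\in\F^g\}\subset\cW .
\]

\begin{Lemma}\label{lm:query}
Fix an integer $d\geq1$, and let $g=6d^5$ and $q=\lceil9N/(dg)\rceil$. Consider a system over $\F$ of at most $3N$ equations in at most $3N$ unknowns, each setting a quadratic form equal to a constant. Suppose it has exactly one solution. For each $w\in\cW$ one can compute in polynomial time a list $\cQ(w)$ of queries which contains
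\begin{equation}\label{eq:basic}
(u,u,0),\quad(u,0,0),\quad(a,u,b(u)),\quad(a',u,b'(u))\qquad\text{for all }u\in\F^g,
\end{equation}
and has the following property. Let $\cA_M$ be the set of $w$ such that $M$ answers all of $\cQ(w)$. There is a map $M^*$, from which the solution can be read off, with $\cA_{M^*}=L_{M^*}$. Every other alternating bilinear map $M$ has $|\cA_M|\le2P^{2g-1}$.
\end{Lemma}

\noindent\textbf{Proof of Lemma \ref{lm:query}.}
Let $s=2d^5$ and $m=sq$, so that $g=3s$ and $dm\ge3N$. Pad the system to $dm$ unknowns, forcing each new unknown to vanish by the equation $x^2=0$. Pad it to $2dm$ equations with trivial ones. It then reads
\[
\sum_{j,j'=1}^dB_{(e,j,j')}(x_j,x_{j'})=c_e\qquad(1\le e\le2d),
\]
where $x_j,c_e\in\F^m$ and each $B_\nu:\F^m\times\F^m\to\F^m$ is bilinear. There are $s$ triples $(\nu,l,l')$ with $\nu=(e,j,j')$ and $l,l'\le d$. We denote the standard basis of $\F^s$ both by $\mathbf f_1,\dots,\mathbf f_s$ and by $\mathbf f_{\nu,l,l'}$.

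Split $\F^g$ into three copies of $\F^s$. Call $M$ \emph{reduced} if it vanishes on each pair of basis vectors that are both in the first copy or both outside it. For $z$ in the first copy, let $M_1(z),M_2(z)\in\F^{sq}=\F^m$ be the restrictions of $M(z,\cdot)$ to the second and third copies. Reduced alternating maps correspond bijectively to pairs of linear maps $M_1,M_2:\F^s\to\F^m$. Prescribing $M_1(z)$ or $M_2(z)$ takes $s$ queries. Let $\bar b,\bar b'\in\F^m$ be the restrictions of $b,b'$ to the second copy. Besides \eqref{eq:basic}, let $\cQ(w)$ express the following requirements:
\begin{enumerate}
\item $M$ is reduced, and $M_1(\mathbf f_l)=0$ for $l>d$;
\item $M_2\big(\sum_{j,j'}\mathbf f_{(e,j,j'),j,j'}\big)=c_e$ for each $e$;
\item $M_2\big(\sum_{l,l'\le d}a_la'_{l'}\,\mathbf f_{\nu,l,l'}\big)=B_\nu(\bar b,\bar b')$ for each $\nu$.
\end{enumerate}
By \eqref{eq:basic}, $\cA_M\subset L_M$. The set $\cA_M$ is empty unless $M$ meets the first two requirements, so assume that it does. Put $x_l=M_1(\mathbf f_l)$ for $l\le d$. For $w\in L_M$ we have $\bar b=\sum_la_lx_l$ and $\bar b'=\sum_la_l'x_l$. The third requirement becomes
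\[
\sum_{l,l'\le d}a_la_{l'}'\,\big[M_2(\mathbf f_{\nu,l,l'})-B_\nu(x_l,x_{l'})\big]=0\qquad\text{for each }\nu .
\]
A nonzero bilinear form vanishes on at most a fraction $2/P$ of the pairs $(a,a')$. So $|\cA_M|\le2P^{2g-1}$ unless all the brackets vanish. If they all vanish, then $\cA_M=L_M$, the map $M$ is determined by $(x_1,\dots,x_d)$, and the second requirement says precisely that this tuple solves the system. Thus exactly one map $M^*$ is of this kind. \quad$\square$

\end{document}
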